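\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\Exp}{E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\poly}{poly}
\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Pd}{\mathsf{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\AM}{\mathsf{AM}}
\newcommand{\coAM}{\mathsf{coAM}}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\PWPP}{\mathsf{PWPP}}
\newcommand{\Sam}{\mathsf{Sam}}
\newcommand{\Bad}{\mathsf{Bad}}
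\newcommand{\Check}{\mathsf{Check}}
\newcommand{\Send}{\mathsf{Send}}

\begin{document}
\title{A Protocol for Simulating Adaptive Reductions\\ to Collision Finding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an $\AM$ protocol that simulates any probabilistic polynomial-time algorithm with access to the recursive collision-finding oracle $\Sam_d$ of constant depth $d$. Each query may depend on all earlier answers. Hence $\BPP^{\Sam_d}\subseteq\AM\cap\coAM$. Haitner, Mahmoody and Xiao (CCC, 2010) obtained this conclusion for algorithms with a constant number of rounds of queries, and the general case remained open.

It follows that, unless the polynomial hierarchy collapses, no black-box reduction bases collision-resistant hashing or constant-round statistically hiding commitment on $\NP$-hardness, and no problem in $\PWPP$ is $\NP$-hard under randomized Turing reductions.

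Our starting point is the idea of Holenstein and K\"unzler to sample an element together with its probability, so that understating the probability makes the element correspondingly harder to obtain. Their guarantee holds on average. For distributions given by circuits we turn it into a uniqueness guarantee, which allows the verifier to reveal all its coins in advance.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

One would like to prove a cryptographic primitive secure by reducing an $\NP$-complete problem to the task of breaking it. A method for ruling out such reductions goes back to Brassard~\cite{Bra79}: let an untrusted prover play the adversary. If a verifier can force the prover to answer like a legitimate adversary, then the reduction becomes a short proof of unsatisfiability, and the polynomial hierarchy collapses.

We study this question for collision finding. Collisions are easy to check, so a deterministic reduction would give $\NP=\coNP$ \cite{MP91}. Randomized reductions are harder to handle. The prover has many collisions to choose from, and it may use its knowledge of the coins to choose those that mislead the reduction. To obtain a collapse one needs a simulation with two properties:

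\begin{quote}
\textbf{Property 1:} The prover cannot do much better than a fixed collision finder that does not see the coins of the reduction.
\end{quote}
\begin{quote}
\textbf{Property 2:} The number of messages is constant, however adaptive the reduction is.
\end{quote}

Haitner, Mahmoody and Xiao~\cite{HMX10} achieve property~1 for the oracle $\Sam_d$ of constant depth $d$, which finds collisions and breaks constant-round statistically hiding commitments. Their simulation spends a constant number of messages on each round of queries. A reduction with $k$ rounds of queries therefore puts $\coNP$ into $\AM[k]$, the class with $k$-round public-coin proofs. This collapses the hierarchy when $k$ is constant. For polynomial $k$ the inclusion is simply true, and their weaker consequences for that case are not known to imply a collapse. Whether a general adaptive reduction can base collision resistance on $\NP$-hardness has, to our knowledge, been open since then.

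\subsection{Contributions of this Paper}

We achieve both properties. Our main result is Theorem~\ref{thm:main}.

\begin{quote}
\textbf{Simulation:} For every constant $d$ we have $\BPP^{\Sam_d}\subseteq\AM\cap\coAM$, with no restriction on adaptivity.
\end{quote}

More generally, $T$ queries of depth $d$ can be simulated with two messages, at the cost of a factor $T^{O(d)}$ in the verifier's time. The exponent is optimal up to a constant factor, unless unsatisfiability of circuits has Arthur--Merlin proofs that are subexponential in the number of variables. In Section~\ref{sec:applications} we derive the following.

\begin{quote}
\textbf{Consequences:} Unless $\NP\subseteq\coAM$, no randomized Turing reduction from an $\NP$-hard language leads to finding collisions or multi-collisions in compressing circuits, or to breaking the binding of a constant-round statistically hiding commitment.
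\end{quote}

The primitive may be constructed in any way. We only assume that the reduction uses the adversary as an oracle. We make no claim about reductions that use the adversary's code, or about general one-way functions.

The main tool is a sampler, given in Section~\ref{sec:sampler}, which produces an element together with its probability from a public seed. Most seeds produce nothing. The fraction of seeds that produce something is essentially independent of the distribution and is known to the verifier. For almost all of these seeds, the prover has exactly one possible answer, and the probability reported in that answer is nearly correct.

\subsection{Related Work}

\paragraph{Reductions from $\NP$-hard problems.}
Feigenbaum and Fortnow~\cite{FF93}, Bogdanov and Trevisan~\cite{BT06} and Akavia et al.~\cite{AGGM06} give barriers for non-adaptive reductions to average-case problems and to inverting one-way functions. General adaptive reductions have been handled in some special cases. Mahmoody and Xiao~\cite{MX10} treat reductions to statistical zero knowledge, and also show that a randomized reduction to any total $\NP$ search problem would make SAT checkable. Ghentiyala, Li and Stephens-Davidowitz~\cite{GLS25} treat range avoidance. Closest to our setting, Bogdanov and Brzuska~\cite{BB15} treat the inversion of functions whose preimage sizes can be verified. Instead of forcing unique answers, they count accepting executions. We use this idea in Section~\ref{sec:simulation}. It does not apply directly to collision finding, because an upper bound on a preimage size of an arbitrary circuit is a $\coNP$-hard statement.

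\paragraph{Collision-finding oracles.}
The oracle $\Sam$ is due to Haitner et al.~\cite{HHRS07}, and extends an oracle of Simon~\cite{Sim98}. It also appears in lower bounds for black-box zero knowledge~\cite{PV10,GWXY10}, which we do not pursue here. The class $\PWPP$ of search problems that reduce to collision finding was defined by Je\v{r}\'abek~\cite{Jer16}. Hub\'a\v{c}ek~\cite{Hub26} shows that in the black-box setting two adaptive collision queries are stronger than one query, so adaptivity cannot just be removed.

\paragraph{Sampling elements with their probabilities.}
The protocol of~\cite{HMX10} samples an output of a circuit along with its approximate probability, using the set lower bound protocol of Goldwasser and Sipser~\cite{GS86}. Holenstein and K\"unzler~\cite{HK13} consider a distribution known only to the prover. They hash in such a way that, outside an unlikely event, $\sum_p\Pr[\text{output}=(x,p)]/p$ is at most about $1$ for every $x$. They then chain the reported probabilities along a transcript to make private coins public. Our sampler is built on their principle that a claim of probability $p$ should be available only with probability proportional to $p$. We implement it by comparing a hash value with a weight, as in priority sampling~\cite{DLT07}. Using the known density of an $\NP$ set to trust claims of non-membership goes back to~\cite{FF93}. What is new here is the use of seeds in which \emph{all but one} of many samples are certified to be inaccurate.

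\section{Preliminaries}

\subsection{Notation and Definitions}
We write $[n]=\{1,\dots,n\}$. For $a,b,\beta\geq0$ we write
\[
a\approx_\beta b\qquad\text{if}\qquad e^{-\beta}b\leq a\leq e^{\beta}b .
\]
This relation is preserved by sums, and the subscripts add under products, quotients and chaining. We often use that $1-\beta\geq e^{-2\beta}$ for $\beta\in[0,1/2]$.

An $\AM$ protocol has two messages. The verifier sends a uniform string, the prover replies, and the verifier decides deterministically. On yes-instances an accepted reply must exist with probability at least $2/3$, and on no-instances with probability at most $1/3$. If $\NP\subseteq\coAM$, then the polynomial hierarchy collapses to its second level~\cite{BHZ87}.

\subsection{Hash Functions and Concentration Bounds}
Let $\cH(a,b)$ be the set of affine maps $\mathbb F_2^a\to\mathbb F_2^b$. Its members correspond to the strings of length $(a+1)b$. For a uniform member, the values at distinct points are uniform and pairwise independent. We identify the range with $[2^b]$ when convenient.

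\begin{lemma}\label{lem:pairwise}
Let $A_1,\dots,A_k$ be pairwise independent events, and let $s=\sum_i\Pr[A_i]$.
\begin{enumerate}[(i)]
\item At least one of them occurs with probability in $[s(1-s),s]$. At least two occur with probability at most $s^2/2$.
\item If $v_i\in[0,1]$ and $Y=\sum_i v_i\mathbf 1_{A_i}$, then $\Var[Y]\leq\Exp[Y]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\sum_{i<j}\Pr[A_i\cap A_j]\leq s^2/2$, so (i) follows from the union bound and inclusion--exclusion. For (ii), note that $\Var[Y]=\sum_iv_i^2\Var[\mathbf 1_{A_i}]\leq\sum_iv_i\Pr[A_i]$.
\end{proof}

\subsection{Set Lower Bounds}
We use the protocol of~\cite{GS86} with one random string that serves all circuits at once. For a circuit $D$ with $\ell$ inputs and one output, let $\#D$ be the number of inputs it accepts.

\begin{lemma}[Certified lower bounds]\label{lem:lower}
There is a deterministic algorithm $\Check$ with the following property. Let $s$ and $1/\eta$ be positive integers. The algorithm takes strings $\sigma,\pi$ of length $\poly(s/\eta)$, a circuit $D$ described by at most $s$ bits and having $\ell\leq s$ inputs, and $K\in[2^\ell]$. It runs in time $\poly(s/\eta)$. Let $\nu_\sigma(D)$ be the largest $K$ such that $\Check(\sigma,D,K,\pi)$ accepts for some $\pi$, or $0$ if there is none. Then with probability at least $0.99$ over $\sigma$,
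\begin{equation}\label{eq:good}
\#D\leq\nu_\sigma(D)\leq e^\eta\cdot\#D\qquad\text{for all such }D.
\end{equation}
\end{lemma}
\begin{proof}
Let $k=4/\eta$ and $r=16(s+4)$. The string $\sigma$ describes $h_1,\dots,h_r\in\cH(ks,ks)$. For $K=1$, the string $\pi$ must contain an accepted input. For $K\geq2$, let $j$ be the integer with $4\leq K^k/2^j<8$, so that $1\leq j\leq ks$. Then $\pi$ must contain, for at least half of the indices $i$, a $k$-tuple of accepted inputs whose image under $h_i$ starts with $j$ zeros. (Tuples are padded to length $ks$.)

Fix $i$. If $\#D\geq K$, the expected number of such tuples is at least $4$. By Lemma~\ref{lem:pairwise}(ii) and Chebyshev's inequality, there is none with probability at most $1/4$. If $\#D<e^{-\eta}K$, the expected number is less than $8e^{-4}<1/4$. By Hoeffding's inequality, except with probability $e^{-r/8}$, a valid $\pi$ exists in the first case and does not exist in the second. There are at most $2^{2s+1}$ pairs $(D,K)$, and $2^{2s+1}e^{-r/8}<0.01$.
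\end{proof}

We call $\sigma$ \emph{good} if (\ref{eq:good}) holds. For every $\sigma$ and every rational $v>0$, the inequality $\nu_\sigma(D)\geq v$ holds if and only if it has a \emph{certificate}, that is, a pair $(K,\pi)$ with $K\geq v$ that $\Check$ accepts.

\subsection{The Collision-Finding Oracle}
For $\cS\subseteq\bits^\ell$ and a circuit $C:\bits^\ell\to\bits^\ell$ we write $\cS_y=\{x\in\cS:C(x)=y\}$. The circuit will be clear from the context.

\begin{definition}[The oracle $\Sam_d$]\label{def:sam}
The calling algorithm first chooses $\ell$, in unary. The oracle keeps a list of subsets of $\bits^\ell$, called \emph{cells}. Initially the list holds only $\bits^\ell$, which has depth $0$. A query consists of an entry $\cS$ of the list, of some depth $i<d$, and a circuit $C:\bits^\ell\to\bits^\ell$. The oracle draws a fresh uniform $x\in\cS$ and returns $y=C(x)$. It appends $\cS_y$ to the list, with depth $i+1$. Entries are never removed, and each may be queried many times.
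\end{definition}

Circuits with fewer inputs or outputs are padded. A query with the identity circuit returns a uniform element of the cell. The oracle of~\cite{HHRS07,HMX10} also reveals the element $x$, with $C$ again fixed before $x$ is drawn. This is simulated by an identity query to $\cS_y$, so the difference amounts to one level of depth.

\section{The Sampler}\label{sec:sampler}

\subsection{Informal Theorem Statement and Discussion}
Suppose the verifier knows the approximate size of a cell $\cS$, and wants to answer the query $(\cS,C)$. It needs a sample $y$ from the distribution $\Pd(y)=|\cS_y|/|\cS|$. It also needs the approximate size of $\cS_y$, so that this cell can be queried later.

\begin{theorem}[The Sampler, informal]
There is a number $\mu$, independent of $\cS$ and $C$, and a way for the prover to \emph{open} a public seed using only set lower bounds, such that the following holds.

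\smallskip\noindent\textbf{Completeness:} For each $y$, a fraction of about $\mu\Pd(y)$ of the seeds have a unique opening, which gives $y$ and a good estimate of $|\cS_y|$.

\smallskip\noindent\textbf{Soundness:} The other seeds that can be opened form a fraction of at most $\eps\mu$.
\end{theorem}

The number $\mu$ is exponentially small. This does no harm, because the prover can search for seeds that have an opening. What matters is that the verifier knows $\mu$. Note also that soundness counts seeds and not openings. An exceptional seed may have exponentially many openings.

\subsection{Technical Overview}

\paragraph{One hash function.}
Assume that $N=|\cS|$ is known, and let $\alpha$ be small. A hash function assigns to each $y$ a uniform \emph{claim} $u(y)\in(0,N/\alpha]$. We say that $y$ is \emph{drawn} if $u(y)\leq|\cS_y|$, which the prover can certify. This happens with probability $\alpha\Pd(y)$, and two elements are rarely drawn together. As in~\cite{HK13}, small claims are proportionally rare: the claim of $y$ is at most $v$ with probability $\alpha v/N$.

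We would like to use $u(y)$ as the estimate of $|\cS_y|$. It is accurate if the draw is \emph{tight}, meaning $u(y)>(1-\gamma)|\cS_y|$. A tight draw occurs with probability about $\gamma\alpha$. A \emph{loose} draw, with $u(y)\leq(1-\gamma)|\cS_y|$, occurs with probability about $(1-\gamma)\alpha$. Neither probability depends on $C$. The obstacle is that tightness is an upper bound on $|\cS_y|$, which the prover cannot certify.

\paragraph{Certifying the other draws.}
Looseness is a lower bound, so it can be certified. We take $m\gg1/\gamma$ hash functions. The prover must show a draw for one of them, and \emph{loose} draws for all the others. If one function is tight and the others are loose, the prover is forced to pick the tight one. If all are loose, it can pick any of them. These two cases have probability about
\[
m\gamma(1-\gamma)^{m-1}\alpha^m\qquad\text{and}\qquad(1-\gamma)^m\alpha^m .
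\]
The second is smaller by a factor of at least $m\gamma$. So among the seeds that can be opened, almost all leave the prover no choice.

\subsection{Theorem Statement}
An \emph{instance} consists of a set $\cS\subseteq\bits^\ell$, a circuit $C$, a rational $N>0$, and numbers $\nu_y\geq0$ for $y\in\bits^\ell$. It is \emph{$\alpha$-accurate} if
\[
N\approx_\alpha|\cS|\qquad\text{and}\qquad|\cS_y|\leq\nu_y\leq e^\alpha|\cS_y|\quad\text{for all }y .
\]
In that case $\cS$ is nonempty, and we let $\Pd(y)=|\cS_y|/|\cS|$.

\begin{theorem}[The Sampler]\label{thm:sampler}
Let $\ell\in\mathbb N$, let $\eps,\gamma\leq1/2$ be powers of two, and let $\alpha=\eps^2\gamma/32$. From $\ell,\eps,\gamma$ alone one can compute, in time $\poly(\ell/(\eps\gamma))$, an integer $B=\poly(\ell/(\eps\gamma))$ and a rational $\mu\in[2^{-B},1]$ with the following property.

For each instance, every seed $\omega\in\bits^B$ has a set of \emph{openings}, and every opening has an \emph{output} $(y,u)$ with $y\in\bits^\ell$ and $u>0$. Some seeds are \emph{clean for} an element $y$. A seed that has an opening and is not clean for any $y$ is \emph{dirty}.

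\smallskip\noindent\textbf{Efficiency:} Openings and the ratio $u/N$ have bit length $\poly(\ell/(\eps\gamma))$, and the output is computable in polynomial time from $N$, $\omega$ and the opening. Being an opening is an $\NP$ statement, provided that the inequalities $\nu_y\geq v$ for $v>0$ are.

\smallskip\noindent If the instance is $\alpha$-accurate, then the following holds for a uniform seed $\omega$.

\smallskip\noindent\textbf{Completeness:} For every $y$ we have $\Pr[\omega\text{ is clean for }y]\approx_\eps\mu\Pd(y)$.

\smallskip\noindent\textbf{Soundness:}
\begin{enumerate}[(i)]
\item A seed that is clean for $y$ has exactly one opening. Its output is $(y,u)$ with $u\approx_{2\gamma}|\cS_y|$.
\item $\Pr[\omega\text{ is dirty}]\leq\eps\mu$.
\end{enumerate}
\end{theorem}

\subsection{The Construction}

\paragraph{Definitions and parameters.}
We let
\[
m=\frac4{\eps\gamma},\qquad M=\frac{2^{\ell+1}}{\alpha^2\gamma},\qquad B=m(\ell+1)\log_2M,\qquad\mu=m\gamma(1-\gamma)^{m-1}\alpha^m .
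\]
Then $m$ and $M$ are powers of two, and $8m\alpha=\eps$. We have $\mu\leq m\alpha\leq1$ and $\mu\geq(\alpha/2)^m\geq M^{-m}\geq2^{-B}$.

For $g\in\cH(\ell,\log_2M)$, viewed as a map into $[M]$, the claim of $y$ is
\[
u_g(y)=\frac{N\cdot g(y)}{\alpha M}.
\]
We say that
\begin{itemize}
\item $g$ \emph{draws} $y$ if $u_g(y)\leq\nu_y$;
\item $g$ is \emph{loose} if $u_g(y)\leq(1-\gamma)\nu_y$ for some $y$;
\item $g$ is \emph{tight for} $y$ if it draws $y$, draws no other element, and is not loose.
\end{itemize}

\paragraph{Seeds and openings.}
A seed describes $m$ such functions, $\omega=(g_1,\dots,g_m)$. An opening of $\omega$ is a pair $(j,y)$ such that $g_j$ draws $y$ and $g_i$ is loose for every $i\neq j$. Its output is $(y,u_{g_j}(y))$. The seed is clean for $y$ if, for some $j$, the function $g_j$ is tight for $y$ and all other $g_i$ are loose.

\subsection{Analysis of the Sampler}
Efficiency is immediate. To certify an opening $(j,y)$, one certifies $\nu_y\geq u_{g_j}(y)$, and for each $i\neq j$ one names an element $y_i$ and certifies $\nu_{y_i}\geq u_{g_i}(y_i)/(1-\gamma)$.

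From now on the instance is $\alpha$-accurate. The remaining assertions follow from a lemma about a single function, whose proof we give last.

\begin{lemma}[One hash function]\label{lem:one}
For uniform $g$ and every $y$,
\begin{align*}
P&:=\Pr[g\text{ is loose}]\approx_{8\alpha}(1-\gamma)\alpha,\\
Q_y&:=\Pr[g\text{ is tight for }y]\approx_{8\alpha}\gamma\alpha\Pd(y),\\
Q'&:=\Pr[g\text{ draws at least two elements}]\leq2\alpha^2 .
\end{align*}
\end{lemma}

\subsubsection{Proof of completeness}
A tight function is not loose, so the $m$ choices of $j$ in the definition of a clean seed give disjoint events. The functions $g_i$ are independent, and $8m\alpha=\eps$. Hence
\[
\Pr[\omega\text{ is clean for }y]=mP^{m-1}Q_y\approx_\eps m\bigl((1-\gamma)\alpha\bigr)^{m-1}\gamma\alpha\Pd(y)=\mu\Pd(y).
\]

\subsubsection{Proof of soundness}
For (i), let $g_j$ be tight for $y$ and let the other functions be loose. Then $(j,y)$ is an opening. Every opening has index $j$, because $g_j$ is not loose, and has element $y$, because $g_j$ draws nothing else. The claim $u=u_{g_j}(y)$ satisfies
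\[
e^{-2\gamma}|\cS_y|\leq(1-\gamma)\nu_y<u\leq\nu_y\leq e^{\alpha}|\cS_y|\leq e^{2\gamma}|\cS_y| .
\]

For (ii), let $(j,y)$ be an opening of a dirty seed. If $g_j$ is loose, then all $m$ functions are loose. Otherwise $g_j$ draws a second element, since it is not tight for $y$. Therefore
\begin{align*}
\Pr[\omega\text{ is dirty}]&\leq P^m+mP^{m-1}Q'
\leq e^\eps\bigl((1-\gamma)\alpha\bigr)^{m-1}(\alpha+2m\alpha^2)\\
&=e^\eps\,\frac{\mu}{m\gamma}\,(1+2m\alpha)
=e^\eps\,\frac{\eps\mu}{4}\Bigl(1+\frac\eps4\Bigr)\leq\eps\mu .
\end{align*}

\subsubsection{The analysis of one hash function}
\begin{proof}[Proof of Lemma~\ref{lem:one}]
Let $a_y=\alpha\nu_y/N$, so that $g$ draws $y$ if and only if $g(y)\leq a_yM$. By accuracy, $a_y\approx_{2\alpha}\alpha\Pd(y)$. In particular
\begin{equation}\label{eq:total}
\sum_y\Pr[g\text{ draws }y]\leq\sum_ya_y\leq\alpha e^{2\alpha}\leq2\alpha\leq\tfrac12 .
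\end{equation}
The bound on $Q'$ now follows from Lemma~\ref{lem:pairwise}(i).

Let $A_y$ be the event $g(y)\leq(1-\gamma)a_yM$, and let $A'_y$ be the event $(1-\gamma)a_yM<g(y)\leq a_yM$. We show that
\begin{equation}\label{eq:events}
\Pr[A_y]\approx_{4\alpha}(1-\gamma)\alpha\Pd(y)\qquad\text{and}\qquad\Pr[A'_y]\approx_{4\alpha}\gamma\alpha\Pd(y).
\end{equation}
If $\cS_y$ is empty, all these quantities vanish. Otherwise $\nu_y\geq1$. Since $N\leq2^{\ell+1}$, we get $a_y\geq\alpha2^{-\ell-1}$, and so $1/M\leq\alpha\gamma a_y$. The number of integers in a half-open interval differs from its length by at most $1$. Thus $\Pr[A_y]$ and $\Pr[A'_y]$ are within $\alpha\gamma a_y$ of $(1-\gamma)a_y$ and $\gamma a_y$, respectively. As $\gamma\leq1-\gamma$, both relative errors are at most $\alpha$. Hence $\Pr[A_y]\approx_{2\alpha}(1-\gamma)a_y$ and $\Pr[A'_y]\approx_{2\alpha}\gamma a_y$, which gives (\ref{eq:events}).

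The function $g$ is loose if and only if some $A_y$ occurs. By Lemma~\ref{lem:pairwise}(i) and (\ref{eq:total}),
\[
(1-2\alpha)\sum_y\Pr[A_y]\leq P\leq\sum_y\Pr[A_y].
\]
It is tight for $y$ if and only if $A'_y$ occurs and no $y'\neq y$ is drawn. Each $g(y')$ is independent of $g(y)$, so a union bound and (\ref{eq:total}) give
\[
(1-2\alpha)\Pr[A'_y]\leq Q_y\leq\Pr[A'_y].
\]
The estimates for $P$ and $Q_y$ follow from (\ref{eq:events}) and $1-2\alpha\geq e^{-4\alpha}$.
\end{proof}

\section{Adaptive Queries in Two Messages}\label{sec:simulation}

\subsection{Theorem Statement and Discussion}

\begin{theorem}[The Simulation]\label{thm:main}
Let $\tau(n)\geq n$, $T(n)\geq2$ and $d(n)\geq1$ be computable in time $\poly(\tau(n))$. Suppose a promise problem is decided with error at most $1/3$ by a randomized algorithm that runs in time $\tau$ and makes at most $T$ adaptive queries to $\Sam_d$. Then the problem and its complement have $\AM$ protocols in which the verifier runs in time $\poly(\tau)\cdot T^{O(d)}$.

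In particular, $\BPP^{\Sam_d}\subseteq\AM\cap\coAM$ for every constant $d$.
\end{theorem}

\paragraph{The dependence on the depth.}
Deep recursion is known to be powerful (compare~\cite{HHRS07}), and the following standard argument shows that the exponent $O(d)$ is the right one. Let $\varphi$ be a circuit on $k=(d-1)b$ variables. Put $f(x)=0^k$ if $\varphi(x)=1$, and $f(x)=x$ otherwise. Let $\cS^{(i)}$ be the set of $x$ for which $f(x)$ starts with $ib$ zeros. Then $|\cS^{(i+1)}|\geq2^{-b}|\cS^{(i)}|$. So querying $\cS^{(i)}$ with the next $b$ output bits of $f$ creates the cell $\cS^{(i+1)}$ after at most $2^b$ attempts in expectation. The cell $\cS^{(d-1)}$ consists of $0^k$ and the satisfying assignments. Thus $O(d2^b)$ queries to $\Sam_d$ decide whether $\varphi$ is satisfiable. Taking $b\approx\log_2k$, a factor $T^{o(d)}$ in the theorem would give $\AM$ proofs of unsatisfiability in time $2^{o(k)}\poly(|\varphi|)$.

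\subsection{The Protocol}

\paragraph{A normal form.}
Fix the input, and call the algorithm $R$. By repetition we reduce its error to $1/10$. We make it deterministic by obtaining its coins from one identity query to $\bits^\ell$, where $\ell\leq\poly(\tau)$. We assume that it makes exactly $T$ queries, and that on \emph{every} sequence of answers it halts in time and makes only legal queries. These changes increase $T$ by a constant factor and $\tau$ polynomially.

The answers $y_1,\dots,y_{t-1}$ now determine the list of cells and the $t$-th query $(\cS,C)$. Membership in any set $\cS_y$ that arises in this way is decided by an efficiently computable circuit of description length at most $s=\poly(\tau)$. We write $\nu_\sigma(\cS_y)$ for the value that Lemma~\ref{lem:lower} assigns to this circuit.

\paragraph{Definitions and protocol parameters.}
Let $W=1000T$, and let $\eps$ be the largest power of two with $\eps\leq1/(100TW)$. Define
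\[
\alpha_i=(\eps^2/64)^{d-i}\quad(0\leq i\leq d),\qquad\gamma_i=\alpha_{i+1}/2\quad(0\leq i<d).
\]
For queries to cells of depth $i$ we use Theorem~\ref{thm:sampler} with parameters $\ell,\eps,\gamma_i$. Since $\eps^2\gamma_i/32=\alpha_i$, this sampler needs an $\alpha_i$-accurate instance. Its estimates have accuracy $2\gamma_i=\alpha_{i+1}$. We use Lemma~\ref{lem:lower} with $\eta=\alpha_0$.

Let $\mu_i$ be the value of $\mu$ at depth $i$. Let $B$ be the largest of the $d$ seed lengths. We take all seeds from $\bits^B$, and each sampler ignores the bits it does not need. Put
\[
Z_i=2^B\mu_i,\qquad F=B+\log_2(1/\eps),\qquad\theta_i=\lfloor2^F/Z_i\rfloor .
\]
Since $1\leq Z_i\leq2^B$, we have
\begin{equation}\label{eq:theta}
\frac{e^{-2\eps}}{Z_i}\leq\frac{1-\eps}{Z_i}\leq\frac{\theta_i}{2^F}\leq\frac1{Z_i}\leq 1 .
\end{equation}

\paragraph{Paths.}
Fix $\sigma$ and functions $f_t\in\cH(\lceil\log_2W\rceil+tB,\,F)$ for $t\in[T]$. A \emph{path} of length $t$ is a sequence
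\[
(w;\ \omega_1,o_1;\ \dots;\ \omega_t,o_t)
\]
as defined next. It determines answers $y_1,\dots,y_t$, and an \emph{estimate} for every entry in the resulting list of cells. Its \emph{name} is $(w,\omega_1,\dots,\omega_t)$.

Every $w\in[W]$ is a path of length $0$, in which the cell $\bits^\ell$ has estimate $2^\ell$. Given a path of length $t-1$, let $(\cS,C)$ be the next query of $R$. Let $i$ be the depth of $\cS$ and $N$ its estimate. The \emph{next instance} of the path consists of $\cS$, $C$, $N$ and the numbers $\nu_y=\nu_\sigma(\cS_y)$. Appending $(\omega_t,o_t)$ gives a path of length $t$ if
\begin{enumerate}[(a)]
\item $o_t$ is an opening of $\omega_t$ for this instance, in the sampler for depth $i$, and
\item $f_t(w,\omega_1,\dots,\omega_t)\leq\theta_i$.
\end{enumerate}
If $o_t$ has output $(y,u)$, then $y_t=y$, and the new entry $\cS_y$ gets the estimate $u$. A path is \emph{accepting} if it has length $T$ and $R$ accepts after the answers $y_1,\dots,y_T$.

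\paragraph{The Simulation Protocol.}
\begin{itemize}
\item[] \textbf{Verifier:} Send uniform and independent $\sigma,f_1,\dots,f_T$.
\item[] \textbf{Prover:} Send $W/2$ accepting paths with distinct names, and a certificate for (a) at every step of every path.
\item[] \textbf{Verifier:} Accept if and only if the names are distinct, all certificates are valid, (b) holds at every step, and $R$ accepts on each path.
\end{itemize}

\subsection{Technical Overview}
About $Z_i$ seeds can be opened at each step, and condition (b) keeps each of them with probability about $1/Z_i$. So a path has on average one extension, and the answer in that extension has nearly the distribution of the true oracle. The paths form an almost critical branching process that starts with $W$ individuals. After $T$ generations, the number of accepting paths is close to $W$ times the acceptance probability of $R$. As in~\cite{BB15}, the prover is free to choose among the paths, since only their number matters.

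One dirty seed could ruin this count. It may have a huge number of openings, among which the prover can search for one that leads to further dirty seeds. For this reason we do not bound the expected number of all paths. Instead we use that the population stays small. There are about $TW$ paths in total, and each has a dirty extension with probability at most $\eps\ll1/(TW)$. With high probability no dirty seed is ever available, even to a prover who knows all the hash functions.

\subsection{Analysis of the Protocol}
Fix a good $\sigma$. All probabilities below are over $f_1,\dots,f_T$, unless we say otherwise. A path is \emph{clean} if each of its seeds is clean for some element, in the instance in which it is used.

\begin{claim}\label{claim:accurate}
In a clean path, every cell $\cS$ of depth $i$ has an estimate $N\approx_{\alpha_i}|\cS|$. Consequently, if the next query is to a cell of depth $i$, then the next instance is $\alpha_i$-accurate. Distinct clean paths have distinct names.
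\end{claim}
\begin{proof}
We use induction on the length. The estimate of $\bits^\ell$ is exact. If the first assertion holds for a path, then the second follows from (\ref{eq:good}) and $\eta\leq\alpha_i$. By soundness~(i) of Theorem~\ref{thm:sampler}, a clean seed then has a unique opening, and the new cell, of depth $i+1$, gets an estimate of accuracy $2\gamma_i=\alpha_{i+1}$. Since the openings are unique, the name determines the path.
\end{proof}

Let $\cX_t$ be the set of clean paths of length $t$. It depends only on $f_1,\dots,f_t$. For $\rho\in\cX_t$, let $v(\rho)$ be the probability that $R$ accepts with the true oracle, given that the first $t$ answers are those of $\rho$. These answers have positive probability, because all cells in $\rho$ are nonempty. Put
\[
Y_t=\sum_{\rho\in\cX_t}v(\rho).
\]
Then $Y_0=W\cdot\Pr[R\text{ accepts}]$, and $Y_T$ is the number of clean accepting paths.

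\begin{lemma}[One generation]\label{lem:step}
Let $t\in[T]$, and fix $f_1,\dots,f_{t-1}$. Over the choice of $f_t$ we have:
\begin{enumerate}[(i)]
\item $\Exp[|\cX_t|]\leq e^\eps|\cX_{t-1}|$.
\item $\Exp[Y_t]\approx_{3\eps}Y_{t-1}$ and $\Var[Y_t]\leq\Exp[Y_t]$.
\item With probability at least $1-\eps|\cX_{t-1}|$, no path in $\cX_{t-1}$ has an extension with a dirty seed.
\end{enumerate}
\end{lemma}

We first derive Theorem~\ref{thm:main} from the lemma. Note that $\eps T\leq10^{-5}$. By part (i), for all $t\leq T$,
\begin{equation}\label{eq:population}
\Exp[Y_t]\leq\Exp[|\cX_t|]\leq e^{\eps T}W\leq2W .
\end{equation}

\subsubsection{Proof of completeness}
On a yes-instance, $Y_0\geq0.9W$. Let $\xi_t=Y_t-\Exp[Y_t\mid f_1,\dots,f_{t-1}]$. Part (ii) of the lemma gives $Y_t\geq(1-3\eps)Y_{t-1}+\xi_t$, and therefore
\[
Y_T\geq Y_0-3\eps\sum_{t=1}^TY_{t-1}+\sum_{t=1}^T\xi_t .
\]
By (\ref{eq:population}) and Markov's inequality, $3\eps\sum_tY_{t-1}$ exceeds $W/5$ with probability at most $30\eps T\leq0.01$. The $\xi_t$ are martingale differences, and $\Exp[\xi_t^2]\leq\Exp[Y_t]\leq2W$ by part (ii). By Chebyshev's inequality,
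\[
\Pr\Bigl[\sum_t\xi_t\leq-W/5\Bigr]\leq\frac{2WT}{(W/5)^2}=0.05 .
\]
Outside these two events $Y_T\geq W/2$. The prover then sends $W/2$ clean accepting paths, whose names are distinct by Claim~\ref{claim:accurate}. Including the probability that $\sigma$ is not good, the verifier accepts with probability at least $0.93$.

\subsubsection{Proof of soundness}
On a no-instance, $Y_0\leq0.1W$. Let $\Bad$ be the event that some path is not clean. In such a path, the first seed that is not clean is dirty, and it extends a clean path. By part (iii) of the lemma and (\ref{eq:population}),
\[
\Pr[\Bad]\leq\sum_{t=1}^T\eps\Exp[|\cX_{t-1}|]\leq2\eps TW\leq0.02 .
\]
Valid certificates exist only if (a) holds. So the verifier accepts only if there are $W/2$ accepting paths, and if $\Bad$ does not occur this means $Y_T\geq W/2$. By part (ii) and Markov's inequality,
\[
\Pr[Y_T\geq W/2]\leq\frac{e^{3\eps T}\cdot0.1W}{W/2}\leq0.21 .
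\]
Including the probability that $\sigma$ is not good, an accepted reply exists with probability at most $0.24$.

\subsubsection{The verifier's running time}
We have $1/\eps=O(T^2)$, so all of $1/\alpha_i$, $1/\gamma_i$ and $1/\eta$ are at most $T^{O(d)}$. Hence $B$, $F$, and the lengths of $\sigma$ and the $f_t$ are at most $\poly(\tau)\cdot T^{O(d)}$. Every estimate is $2^\ell$ times a product of at most $d$ ratios $u/N$, so its bit length obeys a bound of the same form. The verifier checks $WT/2$ steps, each in time polynomial in these quantities.

For the complement of the problem we negate the output of $R$. This proves Theorem~\ref{thm:main}, given Lemma~\ref{lem:step}.

\subsubsection{The analysis of one generation}
\begin{proof}[Proof of Lemma~\ref{lem:step}]
For $\rho\in\cX_{t-1}$ and $\omega\in\bits^B$, let $I(\rho,\omega)$ be the indicator of condition (b) for the name of $\rho$ followed by $\omega$. By Claim~\ref{claim:accurate}, different pairs $(\rho,\omega)$ give different inputs to $f_t$. So these indicators are pairwise independent.

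Fix $\rho$, let $(\cS,C)$ be its next query, and let $i$ be the depth of $\cS$. Then $\Exp[I(\rho,\omega)]=\theta_i/2^F$. The true oracle answers $y$ with probability $\Pd(y)=|\cS_y|/|\cS|$. Writing $v(\rho,y)$ for the acceptance probability after this answer, we have $v(\rho)=\sum_y\Pd(y)v(\rho,y)$, where the sum is over the support of $\Pd$. The next instance of $\rho$ is $\alpha_i$-accurate. By Theorem~\ref{thm:sampler}, the number $c(\rho,y)$ of seeds that are clean for $y$ satisfies
\[
c(\rho,y)\approx_\eps Z_i\Pd(y),
\]
and at most $\eps Z_i$ seeds are dirty.

The clean extensions of $\rho$ correspond one-to-one to the clean seeds with $I(\rho,\omega)=1$. By (\ref{eq:theta}), their expected number is at most $e^\eps$, which proves (i). Their expected contribution to $Y_t$ is
\[
\frac{\theta_i}{2^F}\sum_yc(\rho,y)\,v(\rho,y)\approx_{3\eps}\sum_y\Pd(y)\,v(\rho,y)=v(\rho).
\]
Summing over $\rho$ gives the first part of (ii). The second part is Lemma~\ref{lem:pairwise}(ii), since $Y_t$ is a combination of the indicators $I(\rho,\omega)$ with coefficients in $[0,1]$. Finally, some dirty seed has $I(\rho,\omega)=1$ with probability at most $\eps Z_i\cdot\theta_i/2^F\leq\eps$. A union bound over $\rho$ gives (iii).
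\end{proof}

\section{Collision Resistance Versus NP-Hardness}\label{sec:applications}

\subsection{Theorem Statement and Discussion}

\paragraph{Collisions.}
An instance of \textsc{MultiCollision} consists of an integer $t\geq2$ in unary and a circuit $C:\bits^a\to\bits^b$ with $2^a\geq t2^b$. A solution is a set of $t$ distinct inputs with the same image. The case $t=2$ is the problem that defines $\PWPP$. A language $L$ \emph{reduces} to \textsc{MultiCollision} if there is a probabilistic polynomial-time $R$ such that $R^O$ decides $L$ with error at most $1/3$ for every function $O$ that maps each instance to a solution.

\paragraph{Commitments.}
In a $k$-round bit commitment scheme with security parameter $n$, the receiver sends messages $q_1,\dots,q_k$. The sender holds a bit $b$ and uniform coins $r$ of polynomial length. It replies to $q_i$ with $\Send(1^n,b,r,q_1,\dots,q_i)$, where $\Send$ runs in polynomial time. Its decommitment is computed in polynomial time from $b$, $r$ and the transcript, and the honest receiver accepts it except with negligible probability. The scheme is \emph{statistically hiding} if the transcripts for $b=0$ and $b=1$, with the honest receiver, have negligible statistical distance.

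A cheating sender is a function $A$ that maps $(1^n,q_1,\dots,q_i)$ to a reply, and for $i=k$ also to two decommitments. It \emph{breaks} the scheme if, for all large $n$, with probability at least $1/2$ over the honest receiver's coins these are valid decommitments to $0$ and to $1$. A language $L$ \emph{reduces} to breaking the scheme if there is a probabilistic polynomial-time $R$ such that, for every $A$ that breaks it, $R^A$ decides $L$ with error at most $1/3$ on all sufficiently long inputs. The reduction may rewind $A$ and may query it at any security parameter.

\begin{theorem}\label{thm:applications}
A language $L$ lies in $\AM\cap\coAM$ in each of the following cases:
\begin{enumerate}[(i)]
\item $L$ reduces to \textsc{MultiCollision}.
\item $L$ reduces to breaking a constant-round statistically hiding commitment scheme.
\end{enumerate}
If $L$ is $\NP$-hard, then in either case $\NP\subseteq\coAM$ and the polynomial hierarchy collapses.
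\end{theorem}

Part (i) covers every problem in $\PWPP$. It also covers every efficiently computable family of compressing hash functions. Indeed, an oracle for \textsc{MultiCollision} gives an adversary that finds a collision for \emph{every} key, and a black-box security reduction must work with this adversary.

\subsection{Analysis of the Reductions}
In both cases we choose an adversary at random, and simulate it lazily with $\Sam_d$ for a constant $d$. The resulting algorithm has error at most $0.4$. A majority vote reduces this to $1/3$, and Theorem~\ref{thm:main} applies.

\subsubsection{Proof for collisions}
Given an instance $(t,C)$, one \emph{attempt} does the following. It queries the initial cell with $C$ and obtains $y$. It then makes $2t^2$ identity queries to the new cell, which give independent uniform elements of $C^{-1}(y)$. If $t$ distinct elements appear, it outputs the first $t$ of them. This uses $\Sam_2$.

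Preimage sets of size less than $t$ contain at most $(t-1)2^b\leq(1-1/t)2^a$ inputs in total. So $|C^{-1}(y)|\geq t$ with probability at least $1/t$. In that case the expected number of draws until $t$ distinct elements appear is at most $\sum_{i=0}^{t-1}t/(t-i)\leq t^2$. By Markov's inequality, an attempt succeeds with probability at least $1/(2t)$.

Choose $O$ by letting $O(t,C)$ be the output of an attempt conditioned on success, independently for each instance. Every such $O$ is valid, so $R^O$ errs with probability at most $1/3$ over $O$ and the coins of $R$. Let $\tau$ bound the running time of $R$. We answer each new query by the first success among $2t(\tau+10)$ attempts, and repeated queries from memory. This simulation is exact unless all attempts fail for some query, which has probability at most $\tau e^{-\tau-10}<0.01$.

\subsubsection{Proof for commitments}
We define a random cheating sender $A$. For each $n$, it associates a set of pairs $(b,r)$ with every sequence $(q_1,\dots,q_i)$, where $i\leq k$. The empty sequence gets the set of all pairs. For $i\geq1$, draw a uniform pair from the set of $(q_1,\dots,q_{i-1})$, and let $A$ give the reply of the honest sender who holds this pair. The set of $(q_1,\dots,q_i)$ consists of the pairs in the previous set that give the same reply. For $i=k$, draw $n$ further uniform pairs from the final set. If both values of $b$ occur, $A$ outputs the decommitments of the first pair of each kind. All draws use independent randomness.

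The sets are cells of depth at most $k$. Hence oracle access to $A$ can be simulated exactly with $\Sam_{k+1}$, by creating each cell when it is first needed and storing the answers.

We show that $A$ breaks the scheme with probability $1$. Let $\delta(n)$ be a negligible bound on both the hiding distance and the probability that an honest decommitment is rejected. Fix the receiver's coins. By induction on $i$, the transcript with a random $A$ is distributed like the transcript with an honest sender holding a uniform pair $(b,r)$, and given the transcript that pair is uniform in the associated set. This has two consequences.

First, each of the $n$ final pairs is distributed, jointly with the receiver's view, as in an honest execution. So all their decommitments are valid except with probability $n\delta$. Second, let $1/2+\beta$ be the fraction of pairs with $b=0$ in the final set. This is the conditional probability of $b=0$ given the transcript, so $\Exp[|\beta|]$ is half the hiding distance. Thus $|\beta|>1/4$ with probability at most $2\delta$. If $|\beta|\leq1/4$, the $n$ pairs miss one value of $b$ with probability at most $2(3/4)^n$.

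Altogether, a random $A$ fails at parameter $n$ with probability at most $\kappa(n)=(n+2)\delta(n)+2(3/4)^n$. By Markov's inequality, the probability of choosing an $A$ whose success probability at $n$ is below $1/2$ is at most $2\kappa(n)$. Since $\sum_n\kappa(n)$ converges, the Borel--Cantelli lemma shows that almost every $A$ breaks the scheme.

So for almost every $A$ there is a length $n_0(A)$ beyond which $R^A$ errs with probability at most $1/3$. Choose $n_1$ with $\Pr[n_0(A)>n_1]\leq0.05$. On inputs longer than $n_1$ the simulation errs with probability at most $0.4$, and the finitely many shorter inputs are decided by a table. This proves Theorem~\ref{thm:applications}.

\end{document}
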